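\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\conngon}{conn.gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\End}{End}
\def\bP{{\mathbb P}}
\def\cV{{\mathcal V}}
\def\cU{{\mathcal U}}
\def\cR{{\mathcal R}}

\begin{document}

\title{The gonality gap on the second symmetric product of a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general curve of gonality $\gamma\geq 3$ and genus $g\geq 2\gamma-2$.
The surface $C^{(2)}$ contains the curves $x+C$ and the diagonal, which have gonality $\gamma$, and finitely many curves $E_\psi$ parameterizing pairs of points in the fibers of a gonal map $\psi$.
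We prove that every other irreducible curve on $C^{(2)}$ has gonality at least $\binom{\gamma}{2}$.
The gonality of $E_\psi$ is $\binom{\gamma}{2}$ or $\binom{\gamma}{2}-1$, and it is $\binom{\gamma}{2}$ when $g\geq 3\gamma-3$.
Together with a similar bound for $g=2\gamma-3$, this shows that the connecting gonality of the second symmetric product of a very general curve of genus $g$ is $g^2/8+O(g)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the gonality of the curves lying on the second symmetric product $C^{(2)}$ of a smooth complex projective curve $C$.
Our purpose is to find the least gonality that occurs once the obvious copies of $C$ are set aside.

\smallskip
The \emph{gonality} $\gon(E)$ of an irreducible curve $E$ is the least degree of a non-constant rational function on $E$.
For a projective variety $X$, the \emph{covering gonality} and the \emph{connecting gonality} $\conngon(X)$ are the least gonality of an irreducible curve through one, respectively two, general points of $X$.
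The \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow\bP^{\dim X}$, and $\conngon(X)\leq\irr(X)$.
We refer to \cite{BDELU,CLM,CM} for these invariants.

Bastianelli \cite{B} and Bastianelli--Picoco \cite{BP1} showed that $C^{(k)}$ has covering gonality $\gon(C)$ when $2\leq k\leq4$ and $C$ has genus $g\geq k+4$.
In the same range, and for $C$ not hyperelliptic, bielliptic or a plane quintic, Bastianelli and Picoco \cite{BP2} proved that any curve through a general point which is not of the form $Q+C$ has gonality at least $\gon(C)+1$.
They deduced that $\conngon(C^{(k)})\geq\gon(C)+1$.
This leaves open the actual size of the gap, and that of the connecting gonality.

As for the degree of irrationality, if $C$ is very general of genus $g\geq4$, then $g-1\leq\irr(C^{(2)})\leq\frac29g^2+O(g)$ by \cite{B}.
Izadi, Martin and Zhang \cite[Theorem A]{IMZ} recently proved that $\irr(C^{(2)})=\gamma^2$ for a very general curve of gonality $\gamma\geq4$, provided that $g>\max\{\frac43(\gamma^2-1)-3\gamma+2,\gamma^2\}$.
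None of these lower bounds exceeds the genus of $C$.

\smallskip
The surface $C^{(2)}$ contains two kinds of copies of $C$, namely the curves $C_x:=x+C$ and the diagonal $\Delta$.
Moreover, a simply branched covering $\psi\colon C\to\bP^1$ of degree $m$ defines the irreducible curve
\[
E_\psi:=\big\{x+y\in C^{(2)}\ \big|\ x+y\leq\psi^*(\lambda)\text{ for some }\lambda\in\bP^1\big\}
\]
(cf.\ \cite[\S VIII.3]{ACGH}), which maps to $\bP^1$ with degree $\binom m2$.
Our main result shows that, when $g\geq2\gon(C)-2$, the next gonality after $\gon(C)$ is attained by these curves.
It applies to all curves on $C^{(2)}$, whether they move or not.

\begin{theorem}\label{thm:main}
Let $g\geq4$ and $3\leq\gamma\leq\lfloor\frac{g+3}{2}\rfloor$, and let $C$ be very general among the curves of genus $g$ and gonality $\gamma$.
Let $E\subset C^{(2)}$ be an irreducible curve other than $\Delta$ and the curves $C_x$.
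\begin{itemize}
\item[(i)] If $g\geq2\gamma-2$ and $E$ is none of the finitely many curves $E_\psi$ with $\deg\psi=\gamma$, then
\[
\gon(E)\geq\binom\gamma2.
\]
\item[(ii)] If $g\geq2\gamma-2$ and $E=E_\psi$ with $\deg\psi=\gamma$, then $\binom\gamma2-1\leq\gon(E)\leq\binom\gamma2$.
If moreover $g\geq3\gamma-3$, then $\gon(E)=\binom\gamma2$.
\item[(iii)] In the remaining case $g=2\gamma-3$, we have $\gon(E)\geq\big\lfloor\frac{g(g+2)}8\big\rfloor$.
\end{itemize}
\end{theorem}

In particular, $\binom\gamma2\leq\conngon(C^{(2)})\leq\irr(C^{(2)})\leq\gamma^2$ whenever $g\geq2\gamma-2$.
For curves with very general moduli, the connecting gonality is determined asymptotically.

\begin{corollary}\label{cor:conn}
Let $C$ be a very general curve of genus $g\geq4$. Then
\[
\left\lfloor\frac{g(g+2)}8\right\rfloor\leq\conngon\big(C^{(2)}\big)\leq\binom{\lceil g/2\rceil+2}{2}.
\]
Hence $\conngon(C^{(2)})=\frac18g^2+O(g)$, and $\irr(C^{(2)})\geq\big\lfloor\frac{g(g+2)}8\big\rfloor$.
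\end{corollary}

Thus the upper bound for $\irr(C^{(2)})$ in \cite{B} is asymptotically correct up to a factor of at most $\frac{16}9$.
A quadratic gap also follows on each higher symmetric product.

\begin{corollary}\label{cor:k}
Let $C$ be a very general curve of genus $g\geq4$, let $k\geq2$, and let $E\subset C^{(k)}$ be an irreducible curve.
Then either $E=\{Q+ax\mid x\in C\}$ for some $a\geq1$ and $Q\in C^{(k-a)}$, or $\binom k2\gon(E)\geq\big\lfloor\frac{g(g+2)}8\big\rfloor-1$.
\end{corollary}

The arguments of \cite{B,BP1,BP2,IMZ} rest on the Cayley--Bacharach condition satisfied by a single fiber of a map of low degree (cf.\ \cite{LP}).
We use instead two fibers $D_0,D_\infty$ of a gonal map of $E$, together with the fact that $E$ and this map deform with $C$.
The use of such deformations goes back to the work of Arbarello and Cornalba on pencils \cite{AC2}, and to that of Pirola \cite{P} and Voisin \cite{V} on curves in abelian varieties.
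Here the Schiffer variations at two points of $C$ give, by the residue theorem, an identity for the canonical forms of $C^{(2)}$ vanishing on $D_0\cup D_\infty$.
We then bound the number of these forms by restricting them successively to general curves $C_w$, in the manner of Cartan's test.
The main difficulty is to show that the identity imposes enough conditions at each step, and this is done in Lemma \ref{lem:rankone}.

\smallskip
Section \ref{sec:prel} contains the properties of $C$ that we need, an interpolation lemma and the residue identities.
In Section \ref{sec:proof} we prove Theorem \ref{thm:main} and its corollaries.

\subsection*{Notation}
The ground field is $\mathbb C$.
\emph{General} means outside a proper closed subset, and \emph{very general} means outside a countable union of such subsets.
We put $V:=H^0(C,K_C)$.
Given a space $U$ of sections and a finite set $S\subset C$, we write $U(-S)$ for the subspace of sections vanishing on $S$.
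We call $S$ \emph{dependent} if it fails to impose independent conditions on $V$.

\section{Preliminaries}\label{sec:prel}

From now on, $C$ is as in Theorem \ref{thm:main}, and we set
\[
c:=\max\{0,\,g-2\gamma+2\},\qquad n:=g-c.
\]
So $n=2\gamma-2$ in cases (i) and (ii), and $n=2\gamma-3$ in case (iii).

\subsection{Very general curves of given gonality}\label{sub:gonal}
The coverings of $\bP^1$ of degree $m$ and genus $g$, up to automorphisms of $\bP^1$, form an irreducible family of dimension $2g+2m-5$.
Its general member is simply branched, and its image in $\mathcal M_g$ has dimension $\min\{3g-3,\,2g+2m-5\}$ (see \cite{AC1}).
Hence the tangent space $T\subset H^1(T_C)$ to the $\gamma$-gonal locus has an annihilator $T^\perp\subset H^0(2K_C)$ of dimension $c$.
Furthermore, if $g\geq2\gamma-2$, then $C$ has finitely many pencils $\mathfrak g^1_\gamma$, all simply branched.

We also have $\End(J(C))=\mathbb Z$.
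Indeed, endomorphisms specialize injectively, the closure of the $\gamma$-gonal locus contains the hyperelliptic locus, and some hyperelliptic Jacobians of dimension $g$ have endomorphism ring $\mathbb Z$ (see \cite{Z}).

\begin{lemma}\label{lem:dep}
\begin{itemize}
\item[(a)] If $S\subset C$ is dependent, then $\dim V(-S)\leq g-\gamma+1$.
If equality holds and $g\geq2\gamma-2$, then $S$ is a divisor of a $\mathfrak g^1_\gamma$.
\item[(b)] Let $B\subset C\times C$ be an irreducible curve which is neither the diagonal nor a fiber of a projection.
For general $w\in C$, the set $\{w\}\cup\{y\mid(y,w)\in B\}$ is dependent.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Any $\gamma-1$ points are independent, whence the inequality.
If equality holds, any $\gamma$ points of $S$ move in a pencil.
If moreover $|S|>\gamma$, then $C$ has a $\mathfrak g^2_{\gamma+1}$, and hence infinitely many $\mathfrak g^1_\gamma$, which is impossible for $g\geq2\gamma-2$.

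(b) The correspondence $B$ acts on $V$ as an integer $v$.
Thus $\sum_y\eta(y)\frac{dy}{dw}=v\,\eta(w)$ for all $\eta\in V$.
This is a non-trivial relation, as $y\neq w$ and $\frac{dy}{dw}\neq0$ for general $w$.
\end{proof}

\subsection{Interpolation in rank two}
Let $\cV$ be a finite-dimensional space of rational sections of a vector bundle of rank two on $C$.
The \emph{rank} of a subspace of $\cV$ is the dimension of its image in a general fiber.

\begin{lemma}\label{lem:interp}
Suppose that every subspace of $\cV$ of rank one has dimension at most $\beta$.
If $S\subset C$ consists of $s$ general points, then
\[
\dim\cV(-S)\leq\max\{\dim\cV-2s,\ \beta-s,\ 0\}.
\]
\end{lemma}

\begin{proof}
Assume that $\dim\cV(-S)>\max\{\dim\cV-2s,0\}$.
A general point imposes on a subspace as many conditions as its rank.
So, for a general set $S'$ of $s-1$ points, $\cV(-S')$ has rank one and spans a line subbundle $L_{S'}$.
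All the subsets $S'\subset S$ of $s-1$ points give the same subbundle, because $0\neq\cV(-S)\subset\cV(-S')$.
Thus $L_{S'}$ does not change when one point of $S'$ moves, and so it is a fixed subbundle $L$.
Let $\cV_L\subset\cV$ be the space of sections lying in $L$.
Then $\cV(-S)=\cV_L(-S)$ has dimension $\dim\cV_L-s\leq\beta-s$.
\end{proof}

\subsection{Schiffer variations and residues}\label{sub:schiffer}
Fix a non-constant rational function $u$ on $C$.
We use $du$ to regard differentials and vector fields on $C$ as rational functions, and we evaluate them only at points where $u$ is finite and unramified.

Let $\Gamma$ be a smooth projective curve, possibly disconnected, with an involution $\iota$.
Let $p\colon\Gamma\to C$ and $t\colon\Gamma\to\bP^1$ be non-constant on each component, with $t\circ\iota=t$, and put $q:=p\circ\iota$.
We write $dp,dq$ for $d(u\circ p),d(u\circ q)$.
We assume that $t$ is unramified over $0$ and $\infty$, and that $u$ is finite and unramified on $p(t^{-1}\{0,\infty\})$.

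As $C$ varies in the $\gamma$-gonal locus, the data $(C,\Gamma,\iota,p,t)$ are parameterized by countably many smooth varieties.
Since $C$ is very general, it lies in the image only of those dominating the locus, and it is a regular value for each of them.
Hence we can fix a linear map lifting each class in $T$ to a first order deformation of $(C,\Gamma,\iota,p,t)$.

Let $\xi$ be a finite collection of principal parts of vector fields on $C$.
It defines a first order deformation of $C$, trivialized outside $\Supp\xi$.
For a quadratic differential $\varphi$ regular on $\Supp\xi$, let $\langle\xi,\varphi\rangle$ be the sum of the residues of $\xi\varphi$ on $\Supp\xi$.
Suppose that the class of $\xi$ lies in $T$.
The map $t$ trivializes the corresponding deformation of $\Gamma$ outside its ramification points.
In these trivializations, $p$ and $q$ deform to $p+\varepsilon a_\xi$ and $q+\varepsilon b_\xi$, where $a_\xi$ is a rational section of $p^*T_C$ depending linearly on $\xi$, and $b_\xi=\iota^*a_\xi$.
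Comparing with local trivializations near an arbitrary point of $\Gamma$, we get
\begin{equation}\label{eq:local}
a_\xi=\dot p-\dot t\,\frac{dp}{dt}-p^*\xi,\qquad
b_\xi=\dot q-\dot t\,\frac{dq}{dt}-q^*\xi,
\end{equation}
where $\dot p,\dot q,\dot t$ are holomorphic local sections of $p^*T_C$, $q^*T_C$, $t^*T_{\bP^1}$.

\begin{lemma}\label{lem:phi}
Let $P\in\Gamma$ be a point where $t$ is unramified, and such that $u$ is finite and unramified at $p(P)$.
There is $\varphi_P\in H^0(2K_C+p(P))$, with polar part $du^2/(u-u(p(P)))$ and unique modulo $T^\perp$, such that $a_\xi(P)=\langle\xi,\varphi_P\rangle$ whenever $\xi$ has class in $T$ and $p(P)\notin\Supp\xi$.
\end{lemma}

\begin{proof}
Take any $\varphi\in H^0(2K_C+p(P))$ with this polar part.
If $\xi$ consists of the principal parts of a rational vector field $v$, the deformation is trivial and $a_\xi(P)=-v(p(P))$.
This equals $\langle\xi,\varphi\rangle$ by the residue theorem.
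Hence $a_\xi(P)-\langle\xi,\varphi\rangle$ is a linear function of the class of $\xi$ in $T$.
By Serre duality it is given by an element of $H^0(2K_C)$, unique modulo $T^\perp$, which we add to $\varphi$.
\end{proof}

Let $Z\subset C$ be a set of $c$ general points, so that $T^\perp(-Z)=0$.
We normalize $\varphi_P$ by requiring that it vanish on $Z$.
Then $\varphi_P$ depends rationally on $P$, and it is regular in $P$ wherever Lemma \ref{lem:phi} applies and $p(P)\notin Z$.
The \emph{Schiffer variation} at a general point $z$ is the principal part $(u-u(z))^{-1}\partial_u$.
By adding a unique combination of the Schiffer variations at the points of $Z$, we obtain $\xi_z$ with class in $T$.
Writing $a_z,b_z$ for $a_{\xi_z},b_{\xi_z}$, we have
\[
a_z(P)=\varphi_P(z),\qquad b_z(P)=\varphi_{\iota P}(z).
\]

A section $\sigma\in H^0(\Gamma,p^*K_C\otimes q^*K_C)$ is called \emph{admissible} if it vanishes on $p^{-1}(Z)\cup q^{-1}(Z)$ and, as a rational function, satisfies $\sigma\circ\iota=-\sigma$.
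For general $w\in C$ and $e\in\{-1,0,1\}$, we define
\begin{equation}\label{eq:A}
A_w(\sigma):=\sum_{q(P)=w}\sigma(P)\,\frac{d\log t}{dq}(P)\,\varphi_P,
\qquad
\Phi^e_w(\sigma):=\sum_{q(P)=w}\sigma(P)\,t(P)^e\,\frac{dp}{dq}(P).
\end{equation}
So $A_w(\sigma)$ is a rational quadratic differential on $C$, and $\Phi^e_w(\sigma)$ is a number.
Finally, for $P\in t^{-1}\{0,\infty\}$, we let $\tau$ be the local coordinate $t$ or $1/t$ at $P$, and we put
\[
\nu_P:=\frac{dp}{d\tau}(P)\,\varphi_{\iota P}-\frac{dq}{d\tau}(P)\,\varphi_P .
\]

\begin{lemma}\label{lem:res}
For general $z,w\in C$ and every admissible $\sigma$, we have
\begin{equation}\label{eq:Phi}
\Phi^0_w(\sigma)=0,\qquad
2\Phi^{-1}_w(\sigma)=\sum_{t(P)=0}\sigma(P)\nu_P(w),\qquad
2\Phi^{1}_w(\sigma)=\sum_{t(P)=\infty}\sigma(P)\nu_P(w).
\end{equation}
If moreover $\sigma$ vanishes on $t^{-1}\{0,\infty\}$, then
\begin{equation}\label{eq:sym}
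A_w(\sigma)(z)=A_z(\sigma)(w).
\end{equation}
\end{lemma}

\begin{proof}
By generality, the fibers of $p$ and of $q$ over the points of $Z\cup\{z,w\}$ are reduced and pairwise disjoint, and they avoid the zeros, poles and ramification points of $t$.
Consider the $\iota$-invariant rational $1$-forms
\[
\omega_e:=\sigma\,(b_w\,dp-a_w\,dq)\,t^e,\qquad
\omega:=\sigma\,(a_zb_w-a_wb_z)\,\frac{dt}t .
\]
They are regular at the ramification points of $t$, since there \eqref{eq:local} gives
\[
b_w\,dp-a_w\,dq=\dot q_w\,dp-\dot p_w\,dq,\qquad
(a_zb_w-a_wb_z)\,dt=\det\begin{pmatrix}\dot p_z&\dot q_z&\dot t_z\\ \dot p_w&\dot q_w&\dot t_w\\ dp&dq&dt\end{pmatrix}.
\]
Over $Z$, the simple poles of the $a$'s or of the $b$'s are cancelled by $\sigma$.

The residues of $\omega_e$ on $q^{-1}(w)$ add up to $-\Phi^e_w(\sigma)$, and by invariance so do those on $p^{-1}(w)$.
The only other poles lie over $t=0$ if $e=-1$, and over $t=\infty$ if $e=1$, with residues $\sigma(P)\nu_P(w)$.
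This proves \eqref{eq:Phi}.

If $\sigma$ vanishes on $t^{-1}\{0,\infty\}$, then $\omega$ has poles only over $z$ and $w$.
Its residues add up to $-A_w(\sigma)(z)$ on each of $q^{-1}(w)$ and $p^{-1}(w)$, and to $A_z(\sigma)(w)$ on each of $q^{-1}(z)$ and $p^{-1}(z)$.
This proves \eqref{eq:sym}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first give the main argument, postponing two lemmas, and then we deduce the corollaries.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t$ be a rational function on $E$ of degree $d=\gon(E)$.
The upper bound in (ii) is given by the natural map $E_\psi\to\bP^1$, and the lower bounds to be proved are at most $\binom\gamma2$.
So we may assume that
\begin{equation}\label{eq:small}
d<\binom\gamma2 .
\end{equation}
Let $\Gamma$ be the normalization of the preimage of $E$ in $C\times C$, with projections $p,q$ and with the involution $\iota$ exchanging them.
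Since $E$ is not of the form $C_x$, both projections are non-constant on each component.
We regard $t$ also as a function on $\Gamma$.

After composing $t$ with a general automorphism of $\bP^1$, we are in the setting of Section \ref{sub:schiffer}, and the fibers $D_0,D_\infty\subset E$ consist of $2d$ distinct points outside $\Delta$.
We view $D_0$ and $D_\infty$ as the sets of edges of two simple graphs $G_0$ and $G_\infty$ with vertices on $C$.
The points of $\Gamma$ over $0$ and $\infty$ are then the oriented edges.
The same general choice ensures the following.
\begin{itemize}
\item[(1)] The two graphs have no common vertex.
For each vertex $x$, the map $p$ is injective on $q^{-1}(x)$.
At the points of this fiber, $t$ is unramified, and $u\circ p$, $u\circ q$ are finite and unramified.
\item[(2)] For $P\in t^{-1}(0)$, the degree of the vertex $q(P)$ depends only on the component of $\Gamma$ containing $P$, and $\frac{dp}{dt}(P)$ depends only on $p(P)$.
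(The image of $(p,t)\colon\Gamma\to C\times\bP^1$ is smooth over a general point of $\bP^1$.)
\item[(3)] If $g\geq2\gamma-2$, then $D_0$ is disjoint from every $E_\psi\neq E$ with $\deg\psi=\gamma$.
\end{itemize}
A graph whose vertices all have degree at least $\gamma-1$ has at least $\binom\gamma2$ edges.
Hence, by \eqref{eq:small}, both $G_0$ and $G_\infty$ have a vertex of degree at most $\gamma-2$.

\smallskip
The space $V(-Z)$ has dimension $n$.
We regard $\sigma\in\bigwedge^2V(-Z)$ as an antisymmetric section of $K_C\boxtimes K_C$, whose pullback to $\Gamma$ is admissible.
Let $I\subset\bigwedge^2V(-Z)$ be the subspace of sections vanishing on $D_0\cup D_\infty$.
We orient the edges, and we let $\cR$ be the space of linear relations among the $2d$ corresponding evaluation maps on $\bigwedge^2V(-Z)$.
Then
\begin{equation}\label{eq:count}
2d=\binom n2-\dim I+\dim\cR .
\end{equation}
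For $\eta\in V$, we define $A_w(\eta)$ and $\Phi^e_w(\eta)$ by replacing $\sigma(P)$ with $\eta(p(P))$ in \eqref{eq:A}.
Setting $\sigma_w:=\sigma(\cdot,w)\in V(-w)$, we have $A_w(\sigma)=A_w(\sigma_w)$ and $\Phi_w^e(\sigma)=\Phi_w^e(\sigma_w)$.

\begin{claim}\label{claim:Phi}
For general $w\in C$, both $\Phi^{-1}_w$ and $\Phi^1_w$ are non-zero on $V(-w)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:Phi}]
Let $x$ be a vertex of $G_0$ of degree at most $\gamma-2$.
Then $x$ and its neighbors are independent, so some $\eta\in V(-x)$ vanishes at all the neighbors except exactly one.
Extend $\eta$ to a holomorphic family $\eta_w\in V(-w)$.
By (1), $\Phi^{-1}_w(\eta_w)$ has a pole at $w=x$.
The same argument with $G_\infty$ applies to $\Phi^1_w$.
\end{proof}

Let $r\in\{1,2\}$ be the dimension of the span of $\Phi^{-1}_w$ and $\Phi^1_w$ in $V(-w)^*$, for general $w$.
Consider the space of rational sections of $K_C\oplus2K_C$
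\[
\cV_w:=\big\{(\eta,\,A_w(\eta)+\chi)\ \big|\ \eta\in V(-w),\ \chi\in T^\perp\big\}.
\]
It has dimension $g-1+c$.
It does not depend on $Z$, because changing $Z$ alters each $\varphi_P$ by an element of $T^\perp$.
We set $b:=\gamma-1$ in case (ii), and $b:=\gamma-2$ in cases (i) and (iii).
By Lemma \ref{lem:rankone} below, every subspace of $\cV_w$ of rank one has dimension at most $c+b$.

\begin{claim}\label{claim:I}
We have $\dim I\leq\Sigma:=\sum_{s\geq0}\max\{n-1-r-2s,\ b-s,\ 0\}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:I}]
Take general points $z_1,\dots,z_n\in C$, and let
\[
I_s:=\{\sigma\in I\mid\sigma_{z_1}=\dots=\sigma_{z_s}=0\},
\]
so that $I_0=I$ and $I_n=0$.
Fix $s<n$ and put $w:=z_{s+1}$.
The map $\sigma\mapsto(\sigma_w,A_w(\sigma_w))$ embeds $I_s/I_{s+1}$ in $\cV_w$.
By \eqref{eq:Phi}, its image lies in the subspace $\cV'_w$ of codimension $r$ defined by $\Phi^{\pm1}_w(\eta)=0$.

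For $\sigma\in I_s$, both $\sigma_w$ and $A_w(\sigma_w)$ vanish on $Z$.
They also vanish at $z_i$ for $i\leq s$, because antisymmetry and \eqref{eq:sym} give
\[
\sigma_w(z_i)=-\sigma_{z_i}(w)=0,\qquad A_w(\sigma_w)(z_i)=A_{z_i}(\sigma_{z_i})(w)=0.
\]
Since $\cV'_w$ does not depend on $Z$, the $c+s$ points of $Z\cup\{z_1,\dots,z_s\}$ are general with respect to it.
Lemma \ref{lem:interp} now yields
\[
\dim I_s/I_{s+1}\leq\max\{g-1+c-r-2(c+s),\ b-s,\ 0\},
\]
and we conclude by summing over $s$.
\end{proof}

Evaluating the sum, we find the following values of $\binom n2-\Sigma$.
\begin{equation}\label{eq:table}
\begin{array}{c|cc|cc}
 & n & b & r=2 & r=1\\ \hline
\text{(i)} & 2\gamma-2 & \gamma-2 & \gamma(\gamma-1)-1 & (\gamma-1)^2\\
\text{(ii)} & 2\gamma-2 & \gamma-1 & \gamma(\gamma-1)-3 & (\gamma-1)^2-1\\
\text{(iii)} & 2\gamma-3 & \gamma-2 & (\gamma-1)^2-2 & (\gamma-1)(\gamma-2)
\end{array}
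\end{equation}

\medskip
\underline{Case A:} $r=2$.
By \eqref{eq:count}, the even integer $2d$ is at least the entry of \eqref{eq:table} in the column $r=2$.
This gives $d\geq\binom\gamma2$ in case (i), and $d\geq\binom\gamma2-1$ in case (ii).
In case (iii) we have $\gamma-1=\frac{g+1}2$, so $8d\geq g(g+2)-7$, that is, $d\geq\lfloor g(g+2)/8\rfloor$.

\medskip
\underline{Case B:} $r=1$.
Let $\rho\geq1$ be the number of edges of a spanning forest of $G_0$.
For an edge $P$, the poles of $\nu_P$ are exactly its two endpoints.
A non-trivial combination of the $\nu_P$ indexed by the edges of a forest therefore has a pole, at any leaf of the subforest on which it is supported.
Moreover, a simple graph with a spanning forest of $\rho$ edges has at most $\binom{\rho+1}2$ edges.
So, whatever the value of $r$,
\begin{equation}\label{eq:forest}
\dim\Span\{\nu_P\mid t(P)=0\}\geq\rho\qquad\text{and}\qquad d\leq\binom{\rho+1}2 .
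\end{equation}

By Claim \ref{claim:Phi}, for general $w$ the functional $\Phi^{-1}_w$ is a multiple of $\Phi^1_w$ on $V(-w)$.
Then \eqref{eq:Phi} provides an element of $\cR$ whose coefficients on $D_0$ are the numbers $\nu_P(w)$.
Letting $w$ vary, we obtain $\dim\cR\geq\rho$.
Now \eqref{eq:count} and \eqref{eq:table} give $2d>(\gamma-1)(\gamma-2)$, so that $\rho\geq\gamma-1$ by \eqref{eq:forest}.
Using \eqref{eq:count} again, we see that $2d$ is at least $\gamma(\gamma-1)$, $\gamma(\gamma-1)-1$ and $(\gamma-1)^2$ in the three cases.
These bounds imply those of Case A.

\smallskip
The last assertion of (ii) is Lemma \ref{lem:resolvent} below.
\end{proof}

It remains to prove the two lemmas quoted above.
We keep the notation of the proof, as well as assumption \eqref{eq:small}.

\begin{lemma}\label{lem:rankone}
For general $w\in C$, every subspace of $\cV_w$ of rank one has dimension at most $c+b$.
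\end{lemma}

\begin{proof}
Suppose that for general $w$ there is a maximal subspace of rank one having dimension at least $c+\gamma-1$.
We have to show that we are in case (ii), and that the dimension is exactly $c+\gamma-1$.

Distinct maximal subspaces of rank one meet trivially, and $2(c+\gamma-1)>\dim\cV_w$.
So our subspace is unique, and hence depends rationally on $w$.
It is not contained in $0\oplus T^\perp$, and thus it has the form $\{(\eta,\eta\theta_w)\mid\eta\in U_w\}$.
Here $U_w\subset V(-w)$ has dimension at least $c+\gamma-1$, and $\theta_w$ is a rational $1$-form such that
\begin{equation}\label{eq:theta}
\eta\,\theta_w-A_w(\eta)\in T^\perp\qquad\text{for all }\eta\in U_w .
\end{equation}
The spaces $U_w$ extend to a subbundle of $V\otimes\mathcal O_C$, and $\theta(y,w):=\theta_w(y)$ is a rational function on $C\times C$.
Let $B_w$ be the set of common zeros of $U_w$, and let $B\subset C\times C$ be the closure of the union of the sets $B_w\times\{w\}$ for general $w$.
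Note that $w\in B_w$.

By (2), there is a component $\Gamma'$ of $\Gamma$ such that $q(P)$ has degree at most $\gamma-2$ in $G_0$ for all $P\in\Gamma'\cap t^{-1}(0)$.
We claim that
\begin{equation}\label{eq:B}
(p(P),q(P))\in B\qquad\text{for all }P\in\Gamma'\cap t^{-1}(0).
\end{equation}
Fix such a point $P$, and put $x:=q(P)$ and $\epsilon:=u(w)-u(x)$.

We first show that $\theta$ has no pole along $C\times\{x\}$.
Otherwise, for some $j\geq1$, the form $\epsilon^j\theta_w$ tends to a non-zero rational form $\vartheta$ as $w\to x$.
If $\eta_w$ is a local section of the bundle $U$, then (1) and \eqref{eq:A} give
\[
\lim_{w\to x}\epsilon\,A_w(\eta_w)=\sum_{q(P')=x,\ t(P')=0}\eta_x(p(P'))\,\varphi_{P'},
\]
a sum of at most $\gamma-2$ terms.
Multiplying \eqref{eq:theta} by $\epsilon^j$ and passing to the limit, we find that $U_x\cdot\vartheta$ lies in the span of $T^\perp$ and of these $\varphi_{P'}$.
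So $\dim U_x\leq c+\gamma-2$, a contradiction.

Suppose now that $(p(P),x)\notin B$.
Choose a small closed disc $\Omega$ around $p(P)$ containing no other point of $p(q^{-1}(x))$, such that $\Omega\times\{x\}$ misses $B$ and $\theta$ is regular along $\partial\Omega\times\{x\}$.
For general $w$ near $x$, let $P_w\in q^{-1}(w)$ be the point near $P$.
The space $U_w$ has no common zero in $\Omega$.
By \eqref{eq:theta}, the only pole of $\theta_w$ in $\Omega$ is then $p(P_w)$, and
\[
\frac1{2\pi i}\oint_{\partial\Omega}\theta_w=\frac{d\log t}{dq}(P_w).
\]
As $w\to x$, the left side stays bounded while the right side tends to infinity.
This proves \eqref{eq:B}.

\smallskip
Assume that every component of $B$ other than the diagonal has the form $\{y\}\times C$.
By \eqref{eq:B}, $B_w$ then contains the fixed set $S:=p(\Gamma'\cap t^{-1}(0))$.
For $\eta\in V$, the trace of $p^*\eta$ under $t\colon\Gamma'\to\bP^1$ vanishes, so that
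\[
\sum_{P\in\Gamma'\cap t^{-1}(0)}\eta(p(P))\,\frac{dp}{dt}(P)=0.
\]
By (1) and (2), this is a non-trivial relation among the points of $S$.
Since $w$ is general, Lemma \ref{lem:dep}(a) gives $\dim U_w\leq g-\gamma\leq c+\gamma-2$, a contradiction.

Therefore $B$ has a component as in Lemma \ref{lem:dep}(b), and $B_w$ is dependent.
Hence
\[
c+\gamma-1\leq\dim U_w\leq\dim V(-B_w)\leq g-\gamma+1 .
\]
This forces $g\geq2\gamma-2$ and equality throughout.
By Lemma \ref{lem:dep}(a), $B_w$ is the fiber through $w$ of one of the finitely many gonal maps $\psi$.
Then \eqref{eq:B} shows that $D_0$ meets $E_\psi$, and so $E=E_\psi$ by (3).
\end{proof}

\begin{lemma}\label{lem:resolvent}
If $g\geq3\gamma-3$ and $E=E_\psi$ with $\deg\psi=\gamma$, then \eqref{eq:small} cannot hold.
\end{lemma}

\begin{proof}
The function $u$ was arbitrary, and we take $u=\psi$.
We also write $\psi$ for the function $\psi\circ p=\psi\circ q$ on $\Gamma$; in particular $dp=dq$.
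Let $I_E\subset I$ be the space of sections vanishing on $\Gamma$.
If $\sigma\in I_E$, then $\sigma_w$ vanishes on $Z$ and on the fiber of $\psi$ through $w$, so it lies in a space of dimension $g-\gamma+1-c=\gamma-1$.
The filtration used for Claim \ref{claim:I} gives
\begin{equation}\label{eq:IE}
\dim I_E\leq\sum_{s=0}^{\gamma-1}(\gamma-1-s)=\binom\gamma2 .
\end{equation}

Let $F=\{w_1,\dots,w_\gamma\}\subset C$ be the fiber of $\psi$ over a general $\lambda\in\bP^1$.
We show that the map $\sigma\mapsto(\sigma_{ij}):=(\sigma(w_i,w_j))$ is injective on $I/I_E$.
If $\sigma\in I$ and all the $\sigma_{ij}$ vanish, then for general $z$ the section $\sigma':=\sigma\cdot\frac{\psi-\psi(z)}{\psi-\lambda}$ on $\Gamma$ is holomorphic and admissible, and it vanishes on $t^{-1}\{0,\infty\}$ and on $q^{-1}(z)$.
By \eqref{eq:sym},
\[
\frac{\psi(w)-\psi(z)}{\psi(w)-\lambda}\,A_w(\sigma)(z)=A_w(\sigma')(z)=A_z(\sigma')(w)=0.
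\]
Thus $A_w(\sigma)=0$ for general $w$.
The differentials $\varphi_P$ with $q(P)=w$ have distinct poles, so $\sigma$ vanishes on $q^{-1}(w)$.
Hence $\sigma\in I_E$.

Put $t_{ij}:=t(w_i+w_j)$.
By \eqref{eq:Phi}, the antisymmetric matrix of any $\sigma\in I$ satisfies the $3\gamma$ equations
\[
\Phi^e_{w_j}(\sigma)=\sum_{i\neq j}\sigma_{ij}\,t_{ij}^e=0\qquad(1\leq j\leq\gamma,\ e=-1,0,1).
\]
Let $H$ be the space of linear relations $(h_{j,e})$ among these equations, viewed as functionals on all antisymmetric matrices.
Then
\begin{equation}\label{eq:H}
\dim I/I_E\leq\binom\gamma2-3\gamma+\dim H .
\end{equation}
Again by \eqref{eq:Phi}, each $h\in H$ gives an element of $\cR$, with coefficients $\sum_jh_{j,-1}\nu_P(w_j)$ on $D_0$ and $\sum_jh_{j,1}\nu_P(w_j)$ on $D_\infty$.

We claim that the matrix $(\nu_P(w_j))_{P\in D_0,\,j}$ has rank at least $\gamma-1$.
We have already proved that $d\geq\binom\gamma2-1>\binom{\gamma-1}2$.
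So, by \eqref{eq:forest}, the space $\cU:=T^\perp\oplus\Span\{\nu_P\mid t(P)=0\}$ has dimension at least $c+\gamma-1$.
It does not depend on $Z$, and its second summand is $\cU(-Z)$.

By generic smoothness, $T$ is the kernel of $H^1(T_C)\to H^1(\psi^*T_{\bP^1})$, that is, $T^\perp=d\psi\cdot H^0(K_C-2F)$.
Ballico's theorem \cite{Ba} states that on a general $\gamma$-gonal curve $h^0(jF)=j+1$ for $0\leq j\leq g/(\gamma-1)$.
Therefore $F$ imposes $h^0(K_C-2F)-h^0(K_C-3F)=\gamma-1$ conditions on $T^\perp$, and at least as many on $\cU$.
As $Z$ is general,
\[
\dim\cU(-F-Z)=\max\{0,\ \dim\cU(-F)-c\}\leq\dim\cU(-Z)-(\gamma-1),
\]
which proves the claim.
The same holds for $D_\infty$.

Consequently, on the kernel of $H\to\cR$, each of the vectors $(h_{j,-1})_j$ and $(h_{j,1})_j$ varies in a space of dimension at most one.
If both vanish, then $h_{j,0}$ is independent of $j$.
Hence $\dim\cR\geq\dim H-3$.
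Combining this with \eqref{eq:count}, \eqref{eq:IE} and \eqref{eq:H}, we obtain
\[
2d\geq\binom{2\gamma-2}2-2\binom\gamma2+3\gamma-3=\gamma(\gamma-1),
\]
which contradicts \eqref{eq:small}.
\end{proof}

\begin{remark}
The argument does not decide between the two values in Theorem \ref{thm:main}(ii) when $g<3\gamma-3$.
We do not claim that the bounds in Theorem \ref{thm:main}(iii) and Corollary \ref{cor:k} are optimal.
The exact value of the connecting gonality also remains open: the two bounds in Corollary \ref{cor:conn} differ by a term linear in $g$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:conn}]
Here $\gamma=\lceil g/2\rceil+1$, and $\binom\gamma2=g(g+2)/8$ when $g$ is even.
A curve through two general points of $C^{(2)}$ is not of the form $C_x$, and it differs from any fixed finite set of curves.
So the lower bound follows from parts (i) and (iii) of Theorem \ref{thm:main}.

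By Section \ref{sub:gonal}, $C$ carries an irreducible family of simply branched pencils $\psi$ of degree $\gamma+1$, having dimension $2\gamma-g\geq2$.
The curves $E_\psi$ are irreducible, since the monodromy of $\psi$ is the full symmetric group, and distinct pencils give distinct curves.
Infinitely many of them pass through a general point, and hence one of them passes through two general points.
Its gonality is at most $\binom{\gamma+1}2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:k}]
Write the general point of $E$ as $P=Q+a_1x_1+\dots+a_jx_j$, where $Q$ is fixed, the $a_i$ are positive, and the distinct points $x_i$ all vary with $P$.
If $j=1$, then $E=\{Q+a_1x\mid x\in C\}$.
Otherwise, let $E'$ be an irreducible component of the curve of pairs $(P,x_i+x_l)$ with $i\neq l$.
It covers $E$ with degree at most $\binom k2$, and it maps onto a curve $E''\subset C^{(2)}$ other than $\Delta$ and the curves $C_x$.
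Therefore $\binom k2\gon(E)\geq\gon(E')\geq\gon(E'')$, and Theorem \ref{thm:main} applies to $E''$.
\end{proof}

\end{document}
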